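\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\dif}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\osc}{\operatorname{osc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypotheses}[theorem]{Assumptions}

\begin{document}

\title[Gaussian approximations for steady states]{Gaussian approximations for the steady state of boundary-driven gradient lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
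A lattice gas placed between two reservoirs of different densities settles in a steady state which carries a current. Fluctuating hydrodynamics predicts that the density fluctuations in this state are Gaussian and correlated over macroscopic distances.

We prove this prediction for gradient exclusion processes with a nonlinear isotropic diffusion coefficient, in dimension $d\le3$ and for arbitrary reservoir densities in $(0,1)$. The stationary fluctuation process converges in a negative Sobolev space to an Ornstein--Uhlenbeck process. The main ingredient is a bound, valid in every dimension, on the R\'enyi divergence between the steady state and local equilibrium.

It follows that the two-point correlations converge to an explicit kernel, which vanishes only at equilibrium and may have either sign.

\medskip
\noindent\textbf{Mathematics Subject Classification (MSC2020):} 60K35, 60F17, 82C22, 60H15.
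\end{abstract}

\maketitle

\section{Introduction}

A boundary-driven lattice gas is a system of particles which hop inside a container and are exchanged with reservoirs at its ends. If the reservoirs have different densities, its invariant measure is not reversible and is in general unknown.

Spohn \cite{Sp83} argued from fluctuating hydrodynamics that such a steady state has Gaussian fluctuations with long-range correlations, and he confirmed this for the symmetric simple exclusion process. The prediction has since become part of the macroscopic theory of diffusive systems \cite{Sp91,BDGJL}. For gradient models with a nonlinear diffusion coefficient, the law of large numbers under the steady state is due to Eyink, Lebowitz and Spohn \cite{ELS} in dimension one; see \cite{FLM} for higher dimensions. To our knowledge, the corresponding central limit theorem has remained open.

Stationary fluctuations are understood when the model has an exact structure. The correlation functions of simple exclusion satisfy closed equations \cite{LMO,GJMN}, the weakly asymmetric chain is exactly solvable \cite{DELO}, and the steady state of the zero-range process is a product measure \cite{GNR}. Without such a structure, Jara and Menezes \cite{JM} sharpened the relative entropy method of Yau \cite{Yau} and obtained non-equilibrium fluctuations for weakly asymmetric exclusion in dimension $d\le3$. Landim and Sethuraman \cite{LS} recently treated gradient exclusion processes in the same dimensions. Both results concern a torus, a bounded time interval and an initial law assumed close to local equilibrium. The entropy bound of \cite{JM} grows exponentially with time, so it gives no information on a steady state. It was made uniform in time in \cite{GJMM} for a reaction--diffusion model with a small parameter.

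We treat here nonlinear gradient models with reservoirs, with no smallness condition. The plan comes from the study of the chemostat by Cloez and Fritsch \cite{CF}, who build on \cite{Mel}. One regards the fluctuation as a semi-martingale in the dual of a Sobolev space, controls it along an orthonormal basis, and reads the long-time law from the linear Gaussian limit. As noted in \cite{CF}, this does not determine the long-time law of the particle system itself, because the limits in time and in system size need not commute. Most of our work goes into an estimate which allows us to exchange them.

This estimate combines two inequalities. The first bounds the entropy production by a small multiple of the Dirichlet form and a large multiple of a coarse-grained $L^2$ norm. Its proof uses the one-sided flows of \cite{JM}. The second bounds this norm by a still smaller multiple of the Dirichlet form. It uses a smoothed $H^{-1}$ norm as a Lyapunov function, in the spirit of \cite{CY,GOVW}. Together they close, whatever the strength of the driving. We apply them to a power of the stationary density tilted by the Lyapunov function, and conclude by Herbst's argument. Quadratic tilts of product measures appear in a related context in \cite{BD}.

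\medskip

The results are stated below. Sections \ref{s:not} to \ref{s:prel} contain the notations and the preliminary estimates. Theorem \ref{th:renyi} is proved in Section \ref{s:renyi} and Theorem \ref{th:clt} in Section \ref{s:clt}. Section \ref{s:corr} is devoted to the correlations. It contains the proof of Theorem \ref{th:corr}, a discussion, and an extension to general reservoirs in dimension one.

\subsection*{Main results}

Let $\LL_N=\ZZ\times(\ZZ/N\ZZ)^{d-1}$, with points $x=(x_1,x')$, unit vectors $e_1,\dots,e_d$ and translations $\tau_x$. The container is $\Lambda_N=\{x\in\LL_N:1\le x_1\le N-1\}$, and the other sites form the reservoirs. The macroscopic container is $\Omega=(0,1)\times\mathbb T^{d-1}$. We write $\eta_x\in\{0,1\}$ for the occupation of the site $x$. The dynamics is as follows:
\begin{itemize}
\item along each bond $b=\{x,x+e_j\}$, the two occupations are exchanged at rate $N^2c_b(\eta)$, where $c_b=\tau_xc_j$;
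\item the reservoir sites are resampled independently and infinitely fast, with density $\alpha(x'/N)$ if $x_1\le0$ and $\beta(x'/N)$ if $x_1\ge N$.
\end{itemize}
More precisely, let $\Pi$ denote the average over the reservoir sites with respect to these Bernoulli laws. Let $\nabla_bF$, or $\nabla_{xy}F$ if $b=\{x,y\}$, be the variation of $F$ when $\eta_x$ and $\eta_y$ are exchanged. The process is the Markov chain on $\{0,1\}^{\Lambda_N}$ with generator
\[
L_NF=N^2\sum_b\Pi\,[\,c_b\,\nabla_bF\,].
\]
Only the bonds meeting $\Lambda_N$ contribute. We denote by $\nu^\rho$ the Bernoulli product measure of constant density $\rho$.

\begin{hypotheses}[Rates and reservoirs]\label{hyp}\
\begin{enumerate}
\item Each $c_j$ is a positive local function which does not depend on $\eta_0$ and $\eta_{e_j}$.
\item There are local functions $h_j$ such that $c_j(\eta)(\eta_0-\eta_{e_j})=h_j-\tau_{e_j}h_j$.
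\item The polynomial $\Phi(\rho)=\nu^\rho(h_j)$ does not depend on $j$.
\item The functions $\alpha,\beta:\mathbb T^{d-1}\to(0,1)$ are smooth. If $d=1$, they are two numbers.
\end{enumerate}
\end{hypotheses}

These are the usual conditions of reversibility, gradient structure and isotropy. The standard example is
\begin{equation}\label{eq:example}
c_j=1+a(\eta_{-e_j}+\eta_{2e_j}),\qquad h_j=\eta_0+a(\eta_{-e_j}\eta_0+\eta_0\eta_{e_j}-\eta_{-e_j}\eta_{e_j}),
\end{equation}
with $a>-1/2$, for which $\Phi(\rho)=\rho+a\rho^2$.

The chain is irreducible, and we call $\mu_N$ its invariant law. We will see in Lemma \ref{l:drift} that $\Phi'>0$ on $[0,1]$. Hence there is a unique smooth $\bar\rho:\overline\Omega\to(0,1)$ such that
\[
\Delta\Phi(\bar\rho)=0,\qquad \bar\rho(0,\cdot)=\alpha,\qquad \bar\rho(1,\cdot)=\beta .
\]
Let $\rho_x=\bar\rho(x/N)$ for $x\in\Lambda_N$, and let $\rho_x$ be the reservoir density for $x\notin\Lambda_N$. Set $u_x=\eta_x-\rho_x$. The local equilibrium $\nu$ is the Bernoulli product measure with densities $(\rho_x)$. The compressibility is $\chi(\rho)=\rho(1-\rho)$ and the mobility is $\sigma=\chi\,\Phi'$.

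Let $(\eta(t))_{t\ge0}$ be the chain started from $\mu_N$. The stationary fluctuation process is
\[
Y^N_t(f)=N^{-d/2}\sum_{x\in\Lambda_N}f(x/N)\,(\eta_x(t)-\rho_x).
\]
Let $\cA=\Phi'(\bar\rho)\Delta$ with Dirichlet boundary conditions, and $S_t=e^{t\cA}$. Let $(\varphi_k)_{k\ge1}$ be an orthonormal basis of $L^2(\Omega,\dif z/\Phi'(\bar\rho))$ with $\cA\varphi_k=-\lambda_k\varphi_k$ and $0<\lambda_1\le\lambda_2\le\cdots$. The associated Sobolev spaces $\cH_{-m}$ are defined in Section \ref{s:not}.

\begin{theorem}[Convergence of the stationary fluctuation process]\label{th:clt}
Let Assumptions \ref{hyp} hold, and let $d\le3$, $m\ge7$ and $T>0$. Then $Y^N$ converges in distribution in $\DD([0,T],\cH_{-m})$ to the stationary Gaussian process given by
\begin{equation}\label{eq:OU}
Y_t(\varphi_k)=\int_{-\infty}^te^{-\lambda_k(t-s)}\,\dif G_s(\varphi_k),
\end{equation}
where the $G(\varphi_k)$ are jointly Gaussian two-sided Brownian motions with
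\begin{equation}\label{eq:noise}
\dif\langle G(f),G(g)\rangle_t=2\Big(\int_\Omega\sigma(\bar\rho)\,\nabla f\cdot\nabla g\Big)\dif t .
\end{equation}
Moreover, all joint moments of the variables $Y^N_0(f)$, $f\in C_c^\infty(\Omega)$, converge to those of the limit.
\end{theorem}

In other words, $Y$ is the stationary solution of the linearized equation of fluctuating hydrodynamics,
\[
\partial_tY=\Delta\big(\Phi'(\bar\rho)\,Y\big)+\nabla\cdot\big(\sqrt{2\sigma(\bar\rho)}\,\dot W\big),
\]
with Dirichlet boundary conditions. Its invariant law can be computed, and this gives the correlations of $\mu_N$.

\begin{theorem}[Long-range correlations]\label{th:corr}
Let Assumptions \ref{hyp} hold and $d\le3$. For all $f,g\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:corr}
\lim_{N\to\infty}\frac1{N^d}\sum_{x\ne y}f\Big(\frac xN\Big)g\Big(\frac yN\Big)\operatorname{Cov}_{\mu_N}(\eta_x,\eta_y)
=\int_0^\infty\!\!\int_\Omega\Delta[\sigma(\bar\rho)]\;S_tf\;S_tg\;\dif z\,\dif t .
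\end{equation}
Unless $\alpha$ and $\beta$ are equal to the same constant, this limit is nonzero for some $f$ and $g$ with disjoint supports.
\end{theorem}

Both theorems rest on the following estimate. Let
\[
R_N=1\quad(d=1),\qquad R_N=\log N\quad(d=2),\qquad R_N=N^{d-2}\quad(d\ge3).
\]

\begin{theorem}[Distance to local equilibrium]\label{th:renyi}
Let Assumptions \ref{hyp} hold, in any dimension, and let $F_N$ be the density of $\mu_N$ with respect to the marginal of $\nu$ on $\Lambda_N$. There are $s>1$ and $C<\infty$ such that, for all large $N$,
\[
\nu(F_N^{\,s})\le e^{CR_N}.
\]
\end{theorem}

By Jensen's inequality, the relative entropy of $\mu_N$ with respect to local equilibrium is then $O(R_N)$. In dimension one the density $F_N$ is bounded in $L^s(\nu)$ uniformly in $N$, and the three theorems extend to general reversible reservoirs (Theorem \ref{th:general}).

\section{Central limit theorem}

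\subsection{Functional notations}\label{s:not}

The constants $C,c>0$ depend only on the model and may change from line to line. We use a parameter $\delta\in(0,1/4)$, and only the constants written $C_\delta$ may depend on it, until $\delta$ is fixed in Section \ref{s:renyi}. We always take $N$ large, and in particular $N\ge\delta^{-2}$. The graph distance on $\LL_N$ is $|x-y|$, and $n_x=\min(x_1,N-x_1)$ for $x\in\Lambda_N$. We fix $r\ge8$ such that the $c_j$ and $h_j$ depend only on sites within distance $r/4$ of the origin. Note that
\[
c\le\rho_x\le1-c,\qquad |\rho_x-\rho_y|\le C|x-y|/N\qquad(x,y\in\LL_N).
\]

\subsubsection*{Sobolev spaces}
Let $\cH_m$ be the space of functions $f=\sum f_k\varphi_k$ with $\sum\lambda_k^mf_k^2<\infty$. Its dual $\cH_{-m}$ has the norm $\|y\|_{-m}^2=\sum\lambda_k^{-m}y(\varphi_k)^2$. Every $\cH_m$ contains $C_c^\infty(\Omega)$, since $\cA$ maps this space to itself. For $d\le3$, Sobolev's embedding, elliptic regularity and Weyl's law give
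\begin{equation}\label{eq:basis}
\|\varphi_k\|_{C^3}\le C\|\varphi_k\|_{H^5}\le C\lambda_k^{5/2},\qquad \sum_k\lambda_k^{-2}<\infty .
\end{equation}

\subsubsection*{Functions of the configuration}
Let $D_xW$ be the value of $W$ at $\eta_x=1$ minus its value at $\eta_x=0$, and $\osc_xW=\sup|D_xW|$. The norm of $L^2(\nu)$ is $\|\cdot\|$. The letter $\psi$ always denotes a function of $(\eta_x)_{x\in\Lambda_N}$ with $\|\psi\|=1$. We write
\[
E_\psi[W]=\nu(\psi^2W),\qquad\|W\|_\psi=E_\psi[W^2]^{1/2},\qquad \cK=\cK(\psi)=N^2\sum_b\|\nabla_b\psi\|^2 .
\]
Here $W$ may also depend on finitely many reservoir sites, and $E_\psi[\Pi W]=E_\psi[W]$.

Every function on $\{0,1\}^{\Lambda_N}$ has a unique expansion $W=\sum_{B\subset\Lambda_N}\widehat W(B)\,u_B$, where $u_B=\prod_{x\in B}u_x$. The coefficients are $\widehat W(B)=\nu\big((\prod_{x\in B}D_x)W\big)$. We say that $W$ is \emph{admissible with constant} $a$ if $\widehat W(B)=0$ whenever $B$ has diameter larger than $r$, and
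\[
|\widehat W(\emptyset)|\le aR_N,\qquad|\widehat W(\{x\})|\le a\big(N^{-1}+\one_{n_x\le r}\big),\qquad|\widehat W(B)|\le a\quad\text{if }|B|\ge2 .
\]

\subsubsection*{Smoothing operators}
Vectors of $\RR^{\Lambda_N}$ are extended by zero outside $\Lambda_N$. Their scalar product and norm are $\langle\cdot,\cdot\rangle$ and $|\cdot|_2$. For $x\in\Lambda_N$, let $(\Delta_jv)_x=N^2(v_{x+e_j}-2v_x+v_{x-e_j})$, and let $\Delta_N=\sum_j\Delta_j$. Define
\[
P=e^{\delta^2\Delta_N},\qquad K=(-\Delta_N)^{-1}P,\qquad K_j=\Delta_j\Delta_N^{-1}P .
\]
The $\Delta_j$ have a common orthonormal eigenbasis made of products of sines and exponentials, bounded by $\sqrt2\,N^{-d/2}$. The eigenvalues $\lambda$ of $-\Delta_N$ satisfy $\lambda\ge c$ and $\sum e^{-\delta^2\lambda}\le C_\delta$. Therefore
\begin{equation}\label{eq:kernels}
|P(x,y)|+|K(x,y)|+|K_j(x,y)|\le C_\delta N^{-d}.
\end{equation}
With $u=(u_x)_{x\in\Lambda_N}$, we set
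\[
w=Pu,\qquad w^j=K_ju,\qquad Q=\langle u,Ku\rangle,\qquad\cU=\cU(\psi)=E_\psi\big[|w|_2^2\big].
\]
Thus $w$ is the density fluctuation averaged on the scale $\delta N$, and $Q\ge0$ is a smoothed squared $H^{-1}$ norm. Comparing eigenvalues, we find
\begin{equation}\label{eq:w}
\sum_jw^j=w,\qquad|w^j|_2\le|w|_2,\qquad|w|_2^2\le\delta^{-2}Q .
\end{equation}

\subsection{Martingale properties}\label{s:mart}

\begin{lemma}[Drift of the occupation variables]\label{l:drift}
We have $\Phi'(\rho)=\nu^\rho(c_j)>0$ on $[0,1]$. Uniformly in $x,y\in\LL_N$,
\begin{equation}\label{eq:h}
\nu(\tau_xh_j)=\Phi(\rho_x)+O(N^{-2}),\qquad\nu(D_y\tau_xh_j)=\Phi'(\rho_x)\one_{y=x}+O(N^{-1}).
\end{equation}
If $x_1\in\{0,N\}$, then $\Pi\tau_xh_1$ is constant. Finally, setting $\xi^j_x=\Pi\tau_xh_j-\Phi(\rho_x)$ for $x\in\Lambda_N$,
\begin{equation}\label{eq:drift}
L_Nu=\sum_j\Delta_j\xi^j+q,\qquad\text{with}\quad|q_x|\le C\big(N^{-2}+\one_{n_x=1}\big).
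\end{equation}
\end{lemma}

\begin{proof}
Let $m_j(a)=\nu^\rho(D_ah_j)$. Applying $D_a$ and then $\nu^\rho$ to the gradient condition gives
\[
m_j(a)-m_j(a-e_j)=\nu^\rho(c_j)\,(\one_{a=0}-\one_{a=e_j}).
\]
Since $m_j$ has finite support, $m_j(a)=\nu^\rho(c_j)\one_{a=0}$. Summing over $a$ yields $\Phi'(\rho)=\nu^\rho(c_j)$.

Now view $h_j$ as a multilinear polynomial. Then $\nu(\tau_xh_j)$ is its value at $(\rho_{x+a})_a$. We expand around the constant vector $\rho_x$. The first-order term $\sum_am_j(a)(\rho_{x+a}-\rho_x)$ vanishes, and \eqref{eq:h} follows.

If $x_1\le-1$ or $x_1\ge N$, then $x$ and $x+e_1$ are reservoir sites with the same density. For $b=\{x,x+e_1\}$ we thus have
\[
\Pi(\tau_xh_1-\tau_{x+e_1}h_1)=\Pi[c_b(\eta_x-\eta_{x+e_1})]=0 .
\]
So when $x_1\in\{0,N\}$, we can move $x$ deep into the reservoir without changing $\Pi\tau_xh_1$. This function is therefore constant, and it equals $\Phi(\rho_x)+O(N^{-2})$ by \eqref{eq:h}.

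For $x\in\Lambda_N$, the gradient condition gives
\[
L_Nu_x=N^2\sum_j\Pi\big(\tau_{x+e_j}h_j-2\tau_xh_j+\tau_{x-e_j}h_j\big).
\]
The discrete Laplacian of the smooth harmonic function $\Phi(\bar\rho)$, taken with its true boundary values, is $O(N^{-2})$. Subtracting it gives \eqref{eq:drift}.
\end{proof}

\begin{lemma}[Semi-martingale decomposition]\label{l:mart}
Let $f\in C^3(\overline\Omega)$ vanish on $\partial\Omega$. Then
\[
Y^N_t(f)=Y^N_0(f)+\int_0^tY^N_s(\cA f)\,\dif s+N^{-d/2}\int_0^tW_f(\eta(s))\,\dif s+M^N_t(f),
\]
where $W_f$ is admissible with constant $C\|f\|_{C^3}$ and $M^N(f)$ is a martingale. Its jumps are bounded by $N^{-d/2-1}\|f\|_{C^1}$. Writing $f_x=f(x/N)$, and summing over the bonds meeting $\Lambda_N$,
\begin{equation}\label{eq:bracket}
\frac{\dif}{\dif t}\langle M^N(f),M^N(g)\rangle_t=N^{2-d}\sum_{b=\{x,y\}}(f_x-f_y)(g_x-g_y)\,\Pi\big[c_b(\eta_x-\eta_y)^2\big](\eta(t)).
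\end{equation}
\end{lemma}

\begin{proof}
This is Dynkin's formula. By \eqref{eq:drift},
\[
W_f=\sum_j\langle\Delta_jf,\xi^j\rangle+\langle f,q\rangle-\langle\cA f,u\rangle .
\]
The coefficients of degree at least two are bounded by $C\|f\|_{C^2}$. By \eqref{eq:h}, those of degree one are bounded by $C\|f\|_{C^3}/N$. By \eqref{eq:h} again, and because $|f_x|\le\|f\|_{C^1}/N$ when $n_x=1$, the constant term is bounded by $CN^{d-2}\|f\|_{C^2}$.
\end{proof}

\begin{lemma}[Quadratic form of the generator]\label{l:form}
There is a function $V$, admissible with constant $C$, such that for every $\psi$,
\[
2\,\nu(\psi L_N\psi)\le-c\,\cK+E_\psi[V].
\]
\end{lemma}

\begin{proof}
Let $\theta=\log(\bar\rho/(1-\bar\rho))$. For a bond $b=\{x,y\}$ meeting $\Lambda_N$, with $y=x+e_j$, put $g_b=\theta(y/N)-\theta(x/N)$. The exchange along $b$ multiplies the $\nu$-weight of a configuration by $e^{g_b(\eta_x-\eta_y)}$ and leaves $c_b$ unchanged. Since $2\psi\nabla_b\psi=-(\nabla_b\psi)^2+\nabla_b(\psi^2)$, we obtain the inequality with
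\[
V=N^2\sum_b\Pi\big[c_b\big(e^{g_b(\eta_x-\eta_y)}-1\big)\big],
\]
and each term of this sum has mean zero under $\nu$.

We expand the exponential to second order. In the first-order term, we use the gradient condition and sum by parts. The boundary terms are multiples of $\Pi\tau_xh_1$ with $x_1\in\{0,N\}$, so they are constant by Lemma \ref{l:drift}. Up to an additive constant, $V$ is therefore equal to
\[
\sum_j\sum_{x\in\Lambda_N}\partial_j^2\theta(x/N)\,\Pi\tau_xh_j+\frac12\sum_b\big(\partial_j\theta(x/N)\big)^2\,\Pi\big[c_b(\eta_x-\eta_y)^2\big],
\]
plus a sum over bonds of local functions of size $O(1/N)$. Hence all the coefficients $\widehat V(B)$ are bounded.

Recall that $\nu^\rho(c_b(\eta_x-\eta_y)^2)=2\sigma(\rho)$, and that $\sum_a\nu^\rho(D_ah)=\frac{\dif}{\dif\rho}\nu^\rho(h)$ for any local $h$. For $n_x>r$, we thus get
\[
\widehat V(\{x\})=\big(\Phi'(\bar\rho)\Delta\theta+\sigma'(\bar\rho)|\nabla\theta|^2\big)(x/N)+O(1/N).
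\]
Since $\nabla\bar\rho=\chi(\bar\rho)\nabla\theta$, the bracket equals $\nabla\cdot(\sigma(\bar\rho)\nabla\theta)/\chi(\bar\rho)=\Delta\Phi(\bar\rho)/\chi(\bar\rho)$, which is zero.
\end{proof}

\subsection{Preliminary estimates}\label{s:prel}

The estimates of this section hold for every $\psi$ and do not use stationarity. The first one is classical.

\begin{lemma}[Moving particles]\label{l:move}
If $x$ and $y$ are joined by a simple path $\gamma$ of length $n\le2dN$, then $\|\nabla_{xy}\psi\|^2\le Cn\sum_{b\in\gamma}\|\nabla_b\psi\|^2$. Moreover, for $1\le\ell\le N$,
\begin{equation}\label{eq:hardy}
\sum_{x\in\Lambda_N}e^{-n_x/\ell}\,\|D_x\psi\|^2\le C\,\frac{\ell^2}{N^2}\,\cK .
\end{equation}
In particular, $\sum_x\|D_x\psi\|^2\le C\cK$.
\end{lemma}

\begin{proof}
The exchange of $x$ and $y$ is a product of $2n-1$ exchanges along $\gamma$, each bond being used at most twice. Each of them changes $\nu$ by a factor at most $e^{C/N}$, so all the intermediate laws are bounded by $C\nu$. The first claim follows from the Cauchy--Schwarz inequality.

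Now let $y$ be a nearest reservoir site on the line $x+\ZZ e_1$. Since $\psi$ does not depend on $\eta_y$, we have $\|\nabla_{xy}\psi\|^2=\nu(\eta_x\ne\eta_y)\|D_x\psi\|^2$. So $\|D_x\psi\|^2$ is at most $Cn_x$ times the sum of $\|\nabla_b\psi\|^2$ over the bonds of this line. We conclude with $\sum_nne^{-n/\ell}\le C\ell^2$.
\end{proof}

\begin{lemma}[Integration by parts]\label{l:ibp}
For every $W$ and all $x\ne y$ in $\LL_N$,
\begin{align}
|E_\psi[u_xW]|&\le C\|W\|_\psi\|D_x\psi\|+C\osc_xW,\label{eq:ibp1}\\
|E_\psi[(u_x-u_y)W]|&\le C\|W\|_\psi\Big(\|\nabla_{xy}\psi\|+\frac{|x-y|}N\|D_y\psi\|\Big)+C(\osc_xW+\osc_yW).\label{eq:ibp2}
\end{align}
\end{lemma}

\begin{proof}
Write $\chi_x=\chi(\rho_x)$. For any $F$ we have $\nu(u_xF)=\chi_x\,\nu(D_xF)$. Using the indices $1$ and $0$ for the two values of $\eta_x$,
\begin{equation}\label{eq:alg}
\psi_1^2W_1-\psi_0^2W_0=(\psi_1-\psi_0)(\psi_1W_1+\psi_0W_0)+\psi_1\psi_0(W_1-W_0).
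\end{equation}
Freezing the value of one or two sites multiplies $L^2(\nu)$ norms by at most a constant. So \eqref{eq:ibp1} follows from the Cauchy--Schwarz inequality.

For \eqref{eq:ibp2}, let
\[
I=\eta_x(1-\eta_y)\rho_y(1-\rho_x)-\eta_y(1-\eta_x)\rho_x(1-\rho_y).
\]
Then $\nu(IF)=\chi_x\chi_y\,\nu(F_{10}-F_{01})$, where the indices give the values of $(\eta_x,\eta_y)$. Identity \eqref{eq:alg} with these indices yields
\[
|E_\psi[IW]|\le C\|W\|_\psi\|\nabla_{xy}\psi\|+C(\osc_xW+\osc_yW).
\]
A direct computation shows that
\[
\chi_y\,(u_x-u_y)=I+u_y\,\big[\chi_x-\chi_y-(\rho_x-\rho_y)u_x\big].
\]
The square bracket does not depend on $\eta_y$ and is bounded by $2|\rho_x-\rho_y|$. We apply \eqref{eq:ibp1} at the site $y$ to the last term.
\end{proof}

\begin{lemma}[Averaging]\label{l:avg}
Let $|a|\le r$, and let $(W_x)_{x\in\Lambda_N}$ be functions such that
\[
\osc_{x+a}W_x+\sum_yP(x,y)\osc_yW_x\le\kappa N^{-d}\qquad(x\in\Lambda_N).
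\]
Then
\[
\Big|\sum_xE_\psi\big[(u_{x+a}-w_x)W_x\big]\Big|\le C\delta\,\cK^{1/2}\Big(\sum_x\|W_x\|_\psi^2\Big)^{1/2}+C\kappa .
\]
\end{lemma}

\begin{proof}
The matrix $P$ is the transition kernel, at time $\delta^2N^2$, of the simple random walk with rate one per bond, killed when it leaves $\Lambda_N$. So $0\le P(x,y)\le p(y-x)$, where $p$ is the kernel of the free walk on $\LL_N$, and $\sum_zp(z)|z-a|^2\le C\delta^2N^2$. Let $k_x=1-\sum_yP(x,y)$. The exponential martingale of the first coordinate, with parameter $1/(\delta N)$, gives $k_x\le Ce^{-n_x/(\delta N)}$. We write
\[
u_{x+a}-w_x=\sum_yP(x,y)(u_{x+a}-u_y)+k_xu_{x+a}
\]
and apply Lemma \ref{l:ibp}. The oscillation terms contribute at most $C\kappa$. By the Cauchy--Schwarz inequality, it remains to bound each of the sums
\[
\sum_{x,y}P(x,y)\|\nabla_{x+a,y}\psi\|^2,\qquad\sum_{x,y}P(x,y)\frac{|x+a-y|^2}{N^2}\|D_y\psi\|^2,\qquad\sum_xk_x^2\|D_{x+a}\psi\|^2
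\]
by $C\delta^2\cK$. For the first one, fix $z=y-x$ and apply Lemma \ref{l:move} to the translates of a shortest path from $a$ to $z$. This bounds the sum by $C\sum_zp(z)|z-a|^2N^{-2}\cK$. The other two bounds follow from \eqref{eq:hardy}, with $\ell=N$ and $\ell=\delta N$ respectively.
\end{proof}

We can now prove the first of the two inequalities announced in the introduction.

\begin{lemma}[Bound on admissible functions]\label{l:adm}
If $W$ is admissible with constant $1$, then
\[
|E_\psi[W]|\le C\delta\,\cK+C\delta^{-1}\cU+C_\delta R_N .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ibp1}, $|E_\psi[u_x]|\le C\|D_x\psi\|$. Using \eqref{eq:hardy} with $\ell=N$ and $\ell=r$, the terms of degree one contribute at most
\[
C\big(N^{d/2-1}+N^{(d-3)/2}\big)\cK^{1/2}\le\delta\cK+C_\delta R_N .
\]
In each set $B$ with $|B|\ge2$, choose a site whose first coordinate is maximal. The terms of degree at least two then split into a bounded number of sums
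\[
\Theta=\sum_x\zeta_x\,u_x,\qquad\zeta_x=G_x\,u_{x+A}.
\]
Here $A$ is a nonempty subset of $\{z\ne0:|z|\le r,\ z_1\le0\}$, $|G_x|\le1$, and $G_x=0$ unless $x$ and $x+A$ lie in $\Lambda_N$. We bound $E_\psi[\Theta]$ in three steps.

\smallskip
\emph{A quadratic estimate.} For $J:\LL_N\to\RR$ with finite support, let $H_y=\sum_xJ(y-x)\zeta_x$ and $S=\sum_y\|H_y\|_\psi^2$. We claim that
\begin{equation}\label{eq:quad}
S\le C\big(N^d\|J\|_{\ell^2}^2+\|J\|_{\ell^1}^2\,\cK\big).
\end{equation}
Fix $a\in A$. Then $\sum_yH_y^2=\sum_xu_{x+a}W_x$, with $W_x=G_x\,u_{x+(A\setminus\{a\})}\sum_yJ(y-x)H_y$. Young's convolution inequality gives $\sum_x\|W_x\|_\psi^2\le\|J\|_{\ell^1}^2S$, and
\[
\osc_{x+a}W_x\le\sum_y|J(y-x)|\sum_{a'\in A}|J(y-x-a+a')|\le|A|\,\|J\|_{\ell^2}^2 .
\]
By \eqref{eq:ibp1} and \eqref{eq:hardy}, $S\le C\|J\|_{\ell^1}S^{1/2}\cK^{1/2}+CN^d\|J\|_{\ell^2}^2$. This proves \eqref{eq:quad}.

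\smallskip
\emph{A one-sided flow.} Let $\ell=\lfloor\delta N\rfloor$, and let $U$ be the set of lattice points in $[\ell,2\ell)\times[0,\ell)^{d-1}$. For each $y\in U$, choose a lattice path from $0$ to $y$ which is nondecreasing in every coordinate, starts with the step $e_1$, and stays within distance $C$ of the segment $[0,y]$. Let $J_j(z)$ be the proportion of these paths which use the bond $\{z,z+e_j\}$, and let $J_0=\ell^{-d}\one_U$.

The endpoints of the paths through $z$ lie in a cone of aperture $C/(1+|z|)$. Hence $J_j(z)\le C(1+|z|)^{1-d}$. Since the paths have length at most $C\ell$, we get
\[
\|J_j\|_{\ell^1}\le C\delta N,\qquad N^d\|J_j\|_{\ell^2}^2\le CN^d\sum_{n\le CN}n^{1-d}\le CN^2R_N\qquad(1\le j\le d).
\]
Put $H^j_y=\sum_xJ_j(y-x)\zeta_x$ for $0\le j\le d$. Telescoping along the paths gives
\[
\Theta=\sum_{j=1}^d\sum_y(u_y-u_{y+e_j})H^j_y+\sum_yu_yH^0_y .
\]
If $j\ge1$ and $J_j(y-x)\ne0$, each of the sites $y$ and $y+e_j$ either equals $x$ or has a first coordinate larger than $x_1$. Neither belongs to $x+A$. Therefore $H^j_y$ does not depend on $\eta_y$ or $\eta_{y+e_j}$, and there is no oscillation term in \eqref{eq:ibp2}. Together with \eqref{eq:hardy} and \eqref{eq:quad}, this bounds the $E_\psi$-expectation of the double sum, in absolute value, by
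\[
C\big(N^2R_N+\delta^2N^2\cK\big)^{1/2}N^{-1}\cK^{1/2}\le C\delta\,\cK+C_\delta R_N .
\]

\smallskip
\emph{The averaged term.} We have $E_\psi[u_yH^0_y]=0$ for $y\notin\Lambda_N$. By \eqref{eq:quad}, $S_0=\sum_y\|H^0_y\|_\psi^2\le C\cK+C_\delta$. Also $\osc_zH^0_y\le C\ell^{-d}$ for all $y$ and $z$. Lemma \ref{l:avg} with $a=0$ thus yields
\[
\Big|\sum_{y\in\Lambda_N}E_\psi[u_yH^0_y]\Big|\le S_0^{1/2}\,\cU^{1/2}+C\delta\,S_0^{1/2}\cK^{1/2}+C_\delta\le C\delta\,\cK+\delta^{-1}\cU+C_\delta .\qedhere
\]
\end{proof}

The second inequality uses the monotonicity of $\Phi$. What matters is that $\cK$ comes with the factor $\delta^2$, which beats the factor $\delta^{-1}$ in Lemma \ref{l:adm}.

\begin{lemma}[Lyapunov function]\label{l:lyap}
For $\delta$ small enough,
\begin{equation}\label{eq:lyap}
E_\psi[L_NQ]\le-c\,\cU+C\delta^2\cK+C_\delta R_N .
\end{equation}
Moreover, with $\Gamma=N^2\sum_b\Pi[c_b(\nabla_bQ)^2]$,
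\begin{equation}\label{eq:Q}
|\nabla_bQ|\le C_\delta,\qquad\Gamma\le C|w|_2^2+C_\delta,\qquad E_\psi[Q]\le C(\cU+\cK)+C_\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $v=Ku=(-\Delta_N)^{-1}w$. Then
\begin{equation}\label{eq:v}
|v|_2\le C|w|_2,\qquad N^2\sum_{b=\{x,y\}}(v_x-v_y)^2=\langle v,w\rangle\le C|w|_2^2 .
\end{equation}
For $b=\{x,y\}$, let $k_b=\langle\one_x-\one_y,K(\one_x-\one_y)\rangle\ge0$, where $\one_x=0$ for a reservoir site. We have $N^2\sum_bk_b=\operatorname{tr}P\le C_\delta$, and
\[
\nabla_bQ=2(\eta_y-\eta_x)(v_x-v_y)+(\eta_x-\eta_y)^2k_b .
\]
With \eqref{eq:kernels} and \eqref{eq:v}, this gives the first two bounds in \eqref{eq:Q}. The third follows from \eqref{eq:ibp1} and \eqref{eq:hardy}, because $Q=\sum_xu_xv_x$ and $\osc_xv_x\le C_\delta N^{-d}$.

The same formula shows that $L_NQ\le2\langle v,L_Nu\rangle+C_\delta$. We insert \eqref{eq:drift}. By \eqref{eq:v}, $\sum_{n_x=1}v_x^2\le CN^{-2}|w|_2^2$, so that $|\langle v,q\rangle|\le CN^{d/2-1}|w|_2$. Since $\Delta_jv=-w^j$, we obtain
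\begin{equation}\label{eq:LQ}
E_\psi[L_NQ]\le-2\sum_j\sum_{x\in\Lambda_N}E_\psi\big[w^j_x\big(\tau_xh_j-\Phi(\rho_x)\big)\big]+CN^{d/2-1}\cU^{1/2}+C_\delta .
\end{equation}

Write $h_j=\sum_Ah_{j,A}\prod_{a\in A}\eta_a$, so that $\Phi(\rho)=\sum_Ah_{j,A}\,\rho^{|A|}$. Then
\[
\tau_xh_j=\sum_Ah_{j,A}\prod_{a\in A}(\rho_x+u_{x+a})+O(1/N).
\]
By \eqref{eq:w}, the term $O(1/N)$ contributes at most $CN^{d/2-1}\cU^{1/2}$ to \eqref{eq:LQ}. In each product, we now replace the factors $\rho_x+u_{x+a}$ by $\rho_x+w_x$, one at a time.

Each replacement produces an error $\sum_xE_\psi[(u_{x+a}-w_x)W_x]$, where $W_x$ is the product of $h_{j,A}w^j_x$ and of the other factors. These factors are bounded by $2$, so $\sum_x\|W_x\|_\psi^2\le C\cU$. By \eqref{eq:kernels}, $\osc_yW_x\le C_\delta N^{-d}$, except when $y\in x+(A\setminus\{a\})$. For these few sites we have $\osc_yW_x\le C_\delta$ and $P(x,y)\le C_\delta N^{-d}$. So Lemma \ref{l:avg} applies with $\kappa=C_\delta$, and the error is at most $C\delta\,\cK^{1/2}\cU^{1/2}+C_\delta$.

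After all the replacements, $\tau_xh_j$ has become $\Phi(\rho_x+w_x)$, which does not depend on $j$. As $\sum_jw^j=w$,
\[
E_\psi[L_NQ]\le-2\sum_xE_\psi\big[w_x\big(\Phi(\rho_x+w_x)-\Phi(\rho_x)\big)\big]+C\big(\delta\cK^{1/2}+N^{d/2-1}\big)\cU^{1/2}+C_\delta .
\]
Finally,
\[
\rho_x+w_x=\sum_yP(x,y)\eta_y+\Big(1-\sum_yP(x,y)\Big)\rho_x+\sum_yP(x,y)(\rho_x-\rho_y)
\]
belongs to $[-C\delta,1+C\delta]$. For small $\delta$, we have $\Phi'\ge c$ on this interval. The sum in the previous bound is then at least $c\,\cU$, and \eqref{eq:lyap} follows from Young's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{th:renyi}}\label{s:renyi}

By Lemmas \ref{l:form}, \ref{l:adm} and \ref{l:lyap}, there are constants $c_0,C_0>0$ such that, for all small $\delta$ and all $\psi$,
\begin{align}
2\,\nu(\psi L_N\psi)&\le-(c_0-C_0\delta)\,\cK+C_0\delta^{-1}\cU+C_\delta R_N,\label{eq:A}\\
E_\psi[L_NQ]&\le-c_0\,\cU+C_0\delta^2\cK+C_\delta R_N .\notag
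\end{align}
Let $M=(C_0\delta^{-1}+2)/c_0$. We now fix $\delta$ so small that $C_0\delta+MC_0\delta^2\le c_0/2$. From here on, all constants may depend on this choice. For every $\psi$,
\begin{equation}\label{eq:closed}
2\,\nu(\psi L_N\psi)+M\,E_\psi[L_NQ]\le-\tfrac12c_0\,\cK-2\,\cU+CR_N .
\end{equation}

Write $F=F_N$, which is positive. For $s\ge1$, define
\[
Z(s)=\nu\big(F^se^{(s-1)MQ}\big),\qquad\psi_s=\big(F^se^{(s-1)MQ}/Z(s)\big)^{1/2}.
\]
Let $s>1$, $\gamma=(s-1)/s$ and $g=(Fe^{MQ})^{s-1}$. The invariance of $\mu_N$ gives $\nu(F\,L_Ng)=0$, that is, $E_{\psi_s}[L_Ng/g]=0$. Moreover, $g$ is proportional to $\psi_s^{2\gamma}e^{\gamma MQ}$.

Consider a jump from $\eta$ to $\eta'$, and let $\varDelta=Q(\eta')-Q(\eta)$, which is bounded by \eqref{eq:Q}. For small $\gamma$, the weighted arithmetic--geometric mean inequality gives
\begin{align*}
\frac{g(\eta')}{g(\eta)}-1&\le2\gamma\Big(\frac{\psi_s(\eta')}{\psi_s(\eta)}-1\Big)+(1-2\gamma)\Big(e^{\gamma M\varDelta/(1-2\gamma)}-1\Big)\\
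&\le2\gamma\Big(\frac{\psi_s(\eta')}{\psi_s(\eta)}-1\Big)+\gamma M\varDelta+2\gamma^2M^2\varDelta^2 .
\end{align*}
We multiply by the jump rate, sum over $\eta'$, integrate against $\psi_s^2\nu$ and divide by $\gamma$. This yields
\[
0\le2\,\nu(\psi_sL_N\psi_s)+M\,E_{\psi_s}[L_NQ]+2\gamma M^2E_{\psi_s}[\Gamma].
\]
By \eqref{eq:Q}, the last term is at most $\cU(\psi_s)+C$ when $s\le s_0$, for some $s_0>1$ independent of $N$. So \eqref{eq:closed} implies
\begin{equation}\label{eq:fisher}
\cK(\psi_s)+\cU(\psi_s)\le CR_N,\qquad1\le s\le s_0,
\end{equation}
where the case $s=1$ follows by continuity.

A Bernoulli product measure with densities in $[c,1-c]$ satisfies the logarithmic Sobolev inequality $\nu(\psi^2\log\psi^2)\le C\sum_x\|D_x\psi\|^2$, with $C$ independent of the number of sites \cite{DS}. Since $(\log Z)'(s)=E_{\psi_s}[\log F+MQ]$, we deduce from \eqref{eq:hardy}, \eqref{eq:Q} and \eqref{eq:fisher} that
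\[
s^2\,\frac{\dif}{\dif s}\Big(\frac{\log Z(s)}s\Big)=\nu(\psi_s^2\log\psi_s^2)+M\,E_{\psi_s}[Q]\le CR_N .
\]
As $Z(1)=1$, integration gives $Z(s_0)\le e^{CR_N}$. This proves the theorem, because $Q\ge0$. \qed

\medskip

We record two consequences. By Jensen's inequality and \eqref{eq:w}, the bound on $Z(s_0)$ gives
\begin{equation}\label{eq:expw}
\mu_N\big(e^{c|w|_2^2}\big)\le e^{CR_N}
\end{equation}
for some $c>0$. By H\"older's inequality, for every nonnegative functional $X$ of the trajectory,
\begin{equation}\label{eq:transfer}
\EE_{\mu_N}\big[X^{1-1/s_0}\big]\le e^{CR_N}\,\EE_\nu[X]^{1-1/s_0},
\end{equation}
where the subscript indicates the initial law.

\subsection{Proof of Theorem \ref{th:clt}}\label{s:clt}

We first show that admissible functions are negligible along the stationary process. Below, $\|\cdot\|_p$ is the $L^p$ norm for this process, with $2\le p<\infty$.

\begin{lemma}[Boltzmann--Gibbs principle in the steady state]\label{l:BG}
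If $W$ is admissible with constant $1$, then
\[
\Big\|\sup_{t\le T}\Big|\int_0^tW(\eta(s))\,\dif s\Big|\,\Big\|_p\le C_{p,T}\,(R_N+\log N).
\]
\end{lemma}

\begin{proof}
By stationarity we may take $T=1$. We use the Feynman--Kac bound for a reference measure which need not be invariant, as in \cite{JM}: for any function $U$,
\[
\EE_\nu\Big[\exp\int_0^tU(\eta(s))\,\dif s\Big]\le e^{t\Lambda},\qquad\Lambda=\sup_\psi\big\{\nu(\psi L_N\psi)+E_\psi[U]\big\}.
\]
Indeed, $v_t=e^{t(L_N+U)}1$ satisfies $\frac{\dif}{\dif t}\|v_t\|^2\le2\Lambda\|v_t\|^2$, and the left-hand side is $\nu(v_t)$.

By \eqref{eq:A} and Lemma \ref{l:adm}, we have $\Lambda\le CR_N$ for $U=\pm\varepsilon W-C_1|w|_2^2$, provided the constant $\varepsilon$ is small and $C_1$ is large. Let $I_t=\int_0^tW(\eta(s))\,\dif s$ and $J=\int_0^1|w(\eta(s))|_2^2\,\dif s$. For $t\le1$ we obtain
\[
\EE_\nu\big[e^{\varepsilon|I_t|-C_1J}\big]\le2e^{CR_N}.
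\]
By Jensen's inequality, stationarity and \eqref{eq:expw}, we also have $\EE_{\mu_N}[e^{cJ}]\le e^{CR_N}$. Using \eqref{eq:transfer} and the Cauchy--Schwarz inequality, we find $c'>0$ such that
\[
\EE_{\mu_N}\big[e^{c'|I_t|}\big]\le e^{CR_N},\qquad t\le1 .
\]
Since $|W|\le CN^d$, the supremum of $|I_t|$ is within $C$ of its maximum over the times $iN^{-d}$. So $\EE_{\mu_N}[\exp(c'\sup_{t\le1}|I_t|)]\le CN^de^{CR_N}$, and the lemma follows.
\end{proof}

From now on $d\le3$, so that $N^{-d/2}(R_N+\log N)\to0$. Set
\[
X^N_k(t)=M^N_t(\varphi_k)+N^{-d/2}\int_0^tW_{\varphi_k}(\eta(s))\,\dif s .
\]
Lemma \ref{l:mart} gives
\begin{equation}\label{eq:mild}
Y^N_t(\varphi_k)=e^{-\lambda_kt}\,Y^N_0(\varphi_k)+X^N_k(t)-\lambda_k\int_0^te^{-\lambda_k(t-s)}X^N_k(s)\,\dif s .
\end{equation}
The rest of the proof has two steps.

\subsubsection*{Step 1: Uniform bounds in the Sobolev space}

By \eqref{eq:bracket}, $\langle M^N(f)\rangle_t\le Ct\|f\|_{C^1}^2$. We use the Burkholder inequality in the form
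\[
\big\|\sup_{t\le T}|M_t|\big\|_p\le C_p\Big(\big\|\langle M\rangle_T^{1/2}\big\|_p+\big\|\sup_{t\le T}|M_t-M_{t-}|\big\|_p\Big).
\]
With Lemma \ref{l:BG} and \eqref{eq:basis}, it yields $\|\sup_{t\le T}|X^N_k(t)|\|_p\le C_{p,T}\lambda_k^{5/2}$.

The last two terms of \eqref{eq:mild} are together bounded by $2\sup_{s\le t}|X^N_k(s)|$. Take $t=1$. The variables $Y^N_1(\varphi_k)$ and $Y^N_0(\varphi_k)$ are bounded for fixed $N$ and have the same law, so
\[
(1-e^{-\lambda_1})\,\|Y^N_0(\varphi_k)\|_p\le C_p\lambda_k^{5/2}.
\]
Using \eqref{eq:mild} once more, we obtain
\begin{equation}\label{eq:unif}
\sup_N\big\|\sup_{t\le T}|Y^N_t(\varphi_k)|\big\|_p\le C_{p,T}\,\lambda_k^{5/2}.
\end{equation}
For $m\ge7$, it follows from \eqref{eq:basis} that
\begin{equation}\label{eq:tail}
\sup_N\EE\Big[\sup_{t\le T}\sum_{k>n}\lambda_k^{-m}\,Y^N_t(\varphi_k)^2\Big]\le C_T\sum_{k>n}\lambda_k^{5-m}\xrightarrow[n\to\infty]{}0 .
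\end{equation}

\subsubsection*{Step 2: Identification of the limit}

Let $f,g\in\{\varphi_k:k\ge1\}$. The right-hand side of \eqref{eq:bracket} is an average of uniformly bounded local functions, and its mean under $\nu$ tends to $2\int\sigma(\bar\rho)\nabla f\cdot\nabla g$. Split it into a bounded number of sums of independent variables. Hoeffding's inequality then shows that a deviation of fixed size has $\nu$-probability at most $Ce^{-cN^d}$. Since $R_N=o(N^d)$, its $\mu_N$-probability also tends to zero, by \eqref{eq:transfer}. By stationarity and bounded convergence, the brackets \eqref{eq:bracket} converge in probability to \eqref{eq:noise}.

A sequence of vector martingales whose jumps tend to zero uniformly, and whose predictable brackets converge in probability to a deterministic linear function of time, converges to the corresponding Brownian motion \cite[Theorem 7.1.4]{EK}. With Lemma \ref{l:BG}, we conclude that $(X^N_k)_{k\le n}$ converges in distribution to $(G(\varphi_k)-G_0(\varphi_k))_{k\le n}$ on every bounded time interval.

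Fix $\tau>0$. The processes $(Y^N_t)_{t\le T}$ and $(Y^N_{\tau+t})_{t\le T}$ have the same law. Write \eqref{eq:mild} at time $\tau+t$. By \eqref{eq:unif}, the first term is bounded in $L^2$ by $Ce^{-\lambda_1\tau}\lambda_k^{5/2}$, uniformly in $N$ and $t$. The other terms converge in distribution, jointly for $k\le n$, to the process
\[
\int_{-\tau}^te^{-\lambda_k(t-s)}\,\dif G_s(\varphi_k),\qquad t\le T .
\]
Letting $\tau\to\infty$, we see that $(Y^N(\varphi_k))_{k\le n}$ converges to the process \eqref{eq:OU}. By Fatou's lemma, \eqref{eq:tail} also holds for $Y$, which is therefore continuous in $\cH_{-m}$. The convergence of these finite projections and the uniform bound \eqref{eq:tail} give the convergence in $\DD([0,T],\cH_{-m})$.

Finally, if $f=\sum f_k\varphi_k\in C_c^\infty(\Omega)$, then $\|Y^N_0(f)\|_p\le C_p\sum|f_k|\lambda_k^{5/2}<\infty$ for every $p$. So the moments converge. \qed

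\section{The correlations of the steady state}\label{s:corr}

\subsection{Proof of Theorem \ref{th:corr}}

We write $\bar\sigma=\sigma(\bar\rho)$ and $\bar\chi=\chi(\bar\rho)$. Expanding $f$ and $g$ in the basis $(\varphi_k)$ and using \eqref{eq:OU}, we find
\[
\EE[Y_0(f)Y_0(g)]=2\int_0^\infty\!\!\int_\Omega\bar\sigma\,\nabla S_tf\cdot\nabla S_tg\;\dif z\,\dif t .
\]
The product $S_tf\,S_tg$ vanishes on $\partial\Omega$ together with its gradient. Hence Green's formula gives
\begin{align*}
\frac{\dif}{\dif t}\int_\Omega\bar\chi\,S_tf\,S_tg&=\int_\Omega\bar\sigma\,\big(S_tf\,\Delta S_tg+S_tg\,\Delta S_tf\big)\\
&=\int_\Omega\Delta\bar\sigma\;S_tf\,S_tg-2\int_\Omega\bar\sigma\,\nabla S_tf\cdot\nabla S_tg .
\end{align*}
Call $\cC(f,g)$ the right-hand side of \eqref{eq:corr}. Integrating in time, we obtain
\begin{equation}\label{eq:cov}
\EE[Y_0(f)Y_0(g)]=\int_\Omega\bar\chi\,fg+\cC(f,g).
\end{equation}
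By Theorem \ref{th:clt}, this is the limit of $\operatorname{Cov}(Y^N_0(f),Y^N_0(g))$.

To remove the diagonal terms, we apply \eqref{eq:ibp1}, \eqref{eq:hardy} and \eqref{eq:fisher} with $s=1$. They show that
\[
N^{-d}\sum_x|\mu_N(\eta_x)-\rho_x|\le C(R_N/N^d)^{1/2}\longrightarrow0 .
\]
Since $\operatorname{Var}_{\mu_N}(\eta_x)=\chi(\mu_N(\eta_x))$, the diagonal terms converge to $\int\bar\chi fg$. This proves \eqref{eq:corr}.

Assume now that $\bar\rho$ is not constant. Let $\Sigma=\sigma\circ\Phi^{-1}$. Since $\Phi(\bar\rho)$ is harmonic,
\begin{equation}\label{eq:source}
\Delta\bar\sigma=\Sigma''(\Phi(\bar\rho))\,|\nabla\Phi(\bar\rho)|^2 .
\end{equation}
The function $\Sigma$ is real-analytic near $[\Phi(0),\Phi(1)]$. It is positive inside this interval and vanishes at both ends, so it is not affine. Thus $\Sigma''$ has only finitely many zeros in the interval, and $\Delta\bar\sigma$ is not identically zero. The identity
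\[
\cC(\cA f,g)+\cC(f,\cA g)=-\int_\Omega\Delta\bar\sigma\,fg
\]
then shows that the form $\cC$ is not zero on $C_c^\infty(\Omega)$.

Let $s_t(z,z')\ge0$ be the kernel of $S_t$. The form $\cC$ has the kernel
\[
(z',z'')\longmapsto\int_0^\infty\!\!\int_\Omega\Delta\bar\sigma(z)\,s_t(z,z')\,s_t(z,z'')\,\dif z\,\dif t,
\]
whose $L^1$ norm is at most $C\int_0^\infty\|S_t1\|_{L^2}^2\,\dif t<\infty$. A nonzero integrable kernel cannot be carried by the diagonal. So $\cC(f,g)\ne0$ for some $f$ and $g$ with disjoint supports. \qed

\subsection{Examples and discussion}

\begin{remark}[Sign of the correlations]
By \eqref{eq:source}, the limiting correlations are nonpositive if $\Sigma$ is concave on the range of $\Phi(\bar\rho)$, and nonnegative if it is convex there. For simple exclusion $\Sigma''=-2$, and we recover the negative correlations of \cite{Sp83}. In general, $\Sigma'(\Phi(\rho))=\chi'+\chi\Phi''/\Phi'$. For the model \eqref{eq:example}, the derivative of this expression at $\rho=0$ is $2a-2$. So when $a>1$ and the reservoir densities are low and different, this exclusion process has positive long-range correlations.
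\end{remark}

\begin{remark}[Dimension four and higher]
Theorem \ref{th:clt} fails as stated for $d\ge4$, even for simple exclusion. Take $\alpha=\frac12+\frac14\cos(2\pi z_2)$ and $\beta=\frac12$. The mean profile is discrete harmonic, so
\[
\mu_N(\eta_x)=\frac12+\frac14\cos\Big(\frac{2\pi x_2}N\Big)\frac{\sinh(\kappa_N(1-x_1/N))}{\sinh\kappa_N},\qquad\cosh\frac{\kappa_N}N=2-\cos\frac{2\pi}N .
\]
The profile $\bar\rho$ is given by the same formula with $2\pi$ in place of $\kappa_N$, and $2\pi-\kappa_N\sim(2\pi)^3/(12N^2)$. For suitable $f$, the mean of $Y^N_0(f)$ is therefore of exact order $N^{d/2-2}$. We do not address the fluctuations around the exact mean when $d\ge4$. Non-gradient and anisotropic models are also outside the scope of our proof.
\end{remark}

\subsection{General reservoirs in dimension one}

The reservoirs used so far preserve the gradient structure up to the boundary. In dimension one this is not needed.

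\begin{theorem}[Arbitrary boundary rates]\label{th:general}
Let $d=1$. For the bonds $b$ within a fixed distance of the two ends, replace $c_b$ by any positive local function $\tilde c_b$ of the sites near that end, which depends neither on $N$ nor on the two exchanged variables. Then Theorems \ref{th:clt}, \ref{th:corr} and \ref{th:renyi} remain true, with the same limits.
\end{theorem}

For instance, particles may be created at the site $1$ at rate $N^2\alpha\,\tilde c(\eta)$ and removed at rate $N^2(1-\alpha)\,\tilde c(\eta)$, for any positive local function $\tilde c$ which does not depend on $\eta_1$. The choice $\tilde c=1$ gives the usual reservoirs.

\begin{proof}
Let $c'_b=\tilde c_b-c_b$, and enlarge $r$ so that the modified bonds and their rates involve no site of $\Lambda_N$ with $n_x>r$. We also enlarge the class of admissible functions with constant $a$, by allowing $|\widehat W(B)|\le aN$ for nonempty sets $B\subset\{x:n_x\le r\}$. By \eqref{eq:ibp1}, and \eqref{eq:hardy} with $\ell=r$, such terms satisfy $N|E_\psi[u_B]|\le C\cK^{1/2}$. So Lemma \ref{l:adm} holds for the larger class.

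The gradient structure of the generator was used in three places. For a modified bond $b=\{x,y\}$, put $\xi_b=\Pi[c'_b(\eta_x-\eta_y)]$, and note that $\nu(\xi_b)=O(1/N)$.

In Lemma \ref{l:mart}, $W_f$ gains the terms $N^2(f_y-f_x)\xi_b$. They have size $O(N\|f\|_{C^1})$ and mean $O(\|f\|_{C^1})$, so they are admissible.

In Lemma \ref{l:form}, $V$ gains the terms $N^2\Pi[c'_b(e^{g_b(\eta_x-\eta_y)}-1)]$. They have size $O(N)$ and mean zero, so they are admissible too.

In Lemma \ref{l:lyap}, $\langle v,L_Nu\rangle$ gains the terms $W\xi_b$, where $W=N^2(v_y-v_x)$. The increments of $v$ have sum zero, and $-\Delta_Nv=w$. It follows that $|W|\le\sum_z|w_z|\le N^{1/2}|w|_2$. The same argument applied to $K\one_z$ gives $\osc_zW\le1$ for every $z$. We expand $\xi_b$ in the monomials $u_B$, and apply \eqref{eq:ibp1} and \eqref{eq:hardy} with $\ell=r$. This gives
\[
|E_\psi[W\xi_b]|\le CN^{-1/2}\,\cU^{1/2}\big(1+\cK^{1/2}\big)+C .
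\]
Since $N^{-1/2}\le\delta$, inequality \eqref{eq:lyap} is preserved.

Finally, the right-hand side of \eqref{eq:bracket} changes by $O(1/N)$. Everywhere else we only used that the rates are bounded above and below and do not depend on the exchanged variables. The proofs of the three theorems therefore apply.
\end{proof}

\end{document}
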